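# The Feinberg–Zee Spectrum and the Riley Slice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the almost sure spectrum of the Feinberg–Zee random hopping matrix with entries $\pm1$: it consists of those $\lambda$ for which $\lambda^2$ lies outside the Riley slice of Schottky space. In particular it is a closed Jordan domain. For entries $\pm\sigma$ we prove that the periodic spectra are dense in the almost sure spectrum for every $\sigma\in(0,1]$, and we determine the hole around the origin when $\sigma<1$. This settles conjectures of Chandler-Wilde, Chonchaiya and Lindner and of Chandler-Wilde and Davies.

## 1 Introduction

The random hopping matrices of Feinberg and Zee [9] are among the simplest non-self-adjoint random operators. For $0<\sigma\le1$ and $c\in\Omega_\sigma=\{\pm\sigma\}^{\mathbb Z}$ they act on $\ell^2(\mathbb Z)$ by
$$(A_cf)_n=c_nf_{n-1}+f_{n+1}.$$
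If the $c_n$ are independent and identically distributed, and both signs have positive probability, then by [7] the spectrum is almost surely the compact set
$$S_\sigma=\bigcup_{b\in\Omega_\sigma}\operatorname{Spec}(A_b).$$
Let $\pi_{\infty,\sigma}$ be the corresponding union over periodic $b$. The subscript $\sigma$ is dropped when $\sigma=1$.

Chandler-Wilde, Chonchaiya and Lindner [3] showed that $S$ contains the closed unit disc $\overline{\mathbb D}$, and conjectured that $\pi_\infty$ is dense in $S$. Chandler-Wilde and Davies [5] proved that $\pi_\infty$ is dense in the disc. Their main theorem states that $\overline{\mathbb D}\setminus H_\sigma\subseteq S_\sigma$ for $\sigma<1$, where
$$H_\sigma=\Big\{\varrho e^{i\vartheta}:\ 0\le\varrho<\frac{1-\sigma^2}{\sqrt{1+\sigma^2+2\sigma|\cos2\vartheta|}}\Big\}$$
is the region inside both of the ellipses $\operatorname{Spec}(A_c)$, $c\equiv\pm\sigma$. They conjectured that $H_\sigma$ is free of spectrum, and asked whether $\pi_{\infty,\sigma}$ is dense in $S_\sigma$. Hagger later improved the outer bounds [13] and found infinitely many polynomial symmetries of $\pi_\infty$ [12]. With these, Chandler-Wilde and Hagger [6] showed that $\overline{\pi_\infty}$ contains $1.1\overline{\mathbb D}$ and is the closure of its interior.

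In Theorem 1 we prove that $S_\sigma\cap H_\sigma=\emptyset$. Our main result, Theorem 15, states that
$$S_\sigma=\overline{\pi_{\infty,\sigma}}\quad(0<\sigma\le1),\qquad\qquad S=\{\lambda:\lambda^2\notin\mathcal R\}.$$
Here $\mathcal R$ is the Riley slice, a classical parameter space of Kleinian groups with two parabolic generators.

Most of the work goes into showing that $\overline{\pi_\infty}$ has no holes. To a point outside this set we attach a nested sequence of Farey intervals. Section 5 establishes an angle condition along this sequence. Section 6 deduces that the sequence is finite for a dense set of points, and that the squares of these points lie on pleating rays of $\mathcal R$. Section 7 then obtains resolvent bounds by a normal families argument.

On the side of Kleinian groups, the closest result that we know is Martin's theorem [16] that the roots of a certain semigroup of word polynomials are dense in $\mathbb C\setminus\mathcal R$. The hopping matrix only supplies alternating words with exponents $\pm1$, so that theorem does not apply here. We use Bowditch's Markoff maps [2]. The nested intervals and the angle condition are suggested by Jørgensen's theory of Ford domains [1] and Guéritaud's layered triangulations [10], and the monotone quantity in Lemma 9 by the symplectic relations of Neumann and Zagier [17]. The results on sign matrices and Kleinian groups that we rely on are stated in Propositions 2 and 3.

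## 2 The hole

**Theorem 1.** *If $0<\sigma<1$ then $S_\sigma\cap H_\sigma=\emptyset$. Hence $H_\sigma$ is the component of $\mathbb C\setminus S_\sigma$ that contains $0$.*

**Proof.** Write $A_c=L+V_cR$, where $L$ and $R$ are the left and right shifts and $V_c$ is multiplication by $c$. Let $\lambda=\varrho e^{i\vartheta}\in H_\sigma$ and $D=1+\sigma^2+2\sigma|\cos2\vartheta|$. Define $s\in(0,1)$ by $s/(1-s)=(1-\sigma^2)/(2D)$, and put $\kappa=se^{2i\vartheta}$. Then
$$A_c-\lambda=(L+\kappa R-\lambda)+(V_c-\kappa)R.$$
The first term is a normal operator with symbol $e^{i\vartheta}(e^{i\psi}+se^{-i\psi}-\varrho)$, $\psi\in\mathbb R$. The squared modulus of this symbol is
$$4s\cos^2\psi-2(1+s)\varrho\cos\psi+\varrho^2+(1-s)^2\ \ge\ (1-s)^2\Big(1-\frac{\varrho^2}{4s}\Big).$$
The squared norm of the second term is at most $\sigma^2+s^2+2s\sigma|\cos2\vartheta|$. The first bound exceeds the second by
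$$(1-s)(1-\sigma^2)-sD-\frac{(1-s)^2\varrho^2}{4s}=\frac{1-s}{2(1-\sigma^2)}\big((1-\sigma^2)^2-D\varrho^2\big)>0.$$
So $A_c-\lambda$ is invertible. The last statement holds because $H_\sigma$ is convex and its boundary lies on the two ellipses. $\square$

## 3 Periodic operators and the Riley slice

A *word* is a finite sequence $u=(u_1,\dots,u_n)$ of signs. Put
$$X_{\pm1}(\lambda)=\begin{pmatrix}0&1\\ \mp1&\lambda\end{pmatrix},\qquad T_u=X_{u_n}\cdots X_{u_1},\qquad \tau_u=\operatorname{tr}T_u.$$
Then $\tau_u$ is a monic polynomial of degree $n$. If $u$ has $p$ negative entries, then $(-i)^pT_u$ has determinant one, and we write $\phi_u=(-i)^p\tau_u$ for its trace. By Floquet theory, the periodic operator generated by $u$ has spectrum $\phi_u^{-1}([-2,2])$. Set
$$U=\mathbb C\setminus\overline{\pi_\infty}.$$

**Proposition 2.**

1. *$U$ is invariant under $\lambda\mapsto i\lambda$ and $\lambda\mapsto\bar\lambda$, and does not meet $\overline{\mathbb D}$* [4, 5].
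2. *If $c\in\Omega$, the eigenvalues of the compression of $A_c$ to any finite interval lie in $\pi_\infty$* [4, Theorem 4.1].
3. *Suppose that the last two entries of $u$ differ and that interchanging them does not alter $\tau_u$. Then $\tau_u(U)\subseteq U$* ([12]; see also [6, Section 3]).

The *Farey intervals* are generated from $[0/1,1/1]$ by repeatedly cutting an interval $[r,s]=[p/q,p'/q']$ in two at its mediant $r\oplus s=(p+p')/(q+q')$. We write $r\ominus s$ for the endpoint of the parent interval that is neither $r$ nor $s$. For the initial interval, $r\ominus s=1/0$.

Let $G_\rho$ be the group generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\rho&1\end{smallmatrix}\right)$. The *Riley slice* $\mathcal R$ is the set of $\rho$ for which $G_\rho$ is discrete, is free on these generators, and has a four times punctured sphere as the quotient of its ordinary set. It is invariant under $\rho\mapsto-\rho$. The traces of the words representing simple closed curves on this sphere are the *Farey polynomials*. They are determined [8] by
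$$\Phi_{1/0}=2,\qquad\Phi_{0/1}=2-\rho,\qquad\Phi_{1/1}=2+\rho,\qquad\Phi_{r\oplus s}=8-\Phi_r\Phi_s-\Phi_{r\ominus s}.\tag{1}$$

**Proposition 3.**

1. *$\mathcal R$ is the exterior of a Jordan curve* (Ohshika and Miyachi [19]).
2. *If $0<p/q<1$, the component of $\{\rho:\Phi_{p/q}(\rho)\in\mathbb R,\ |\Phi_{p/q}(\rho)|>2\}$ with asymptotic direction $e^{i\pi p/q}$ lies in $\mathcal R$* (Keen and Series [14], as corrected in [15, Theorem 2.4]).

The component in part 2 is called a pleating ray. The parameter in [14, 15] is the negative of the one in (1). We put $\widetilde{\mathcal R}=\{\lambda:\lambda^2\in\mathcal R\}$.

**Lemma 4.** $\widetilde{\mathcal R}\subseteq U$.

**Proof.** As $\widetilde{\mathcal R}$ is open, it suffices to exclude a point $\lambda\in\widetilde{\mathcal R}\cap\pi_\infty$. After doubling the period, $\tau_u(\lambda)\in[-2,2]$ for a word $u$ of even length $n$ with product $1$. Write $u_j=e_je_{j-1}$ with signs $e_j$ and $e_0=e_n$. We have
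$$\operatorname{diag}(1,e_j)\,X_{u_j}(\lambda)\operatorname{diag}(1,e_{j-1})=e_{j-1}X_1(e_j\lambda),\qquad X_1(a)X_1(b)=-\begin{pmatrix}1&0\\a&1\end{pmatrix}\begin{pmatrix}1&-b\\0&1\end{pmatrix}.$$
A diagonal conjugation now shows that $\pm\tau_u(\lambda)$ is the trace of a fixed word in the generators of $G_{\lambda^2}$. Since $\tau_u$ is an open map, we may move $\lambda$ within $\widetilde{\mathcal R}$ so that this trace is $2\cos\pi\vartheta$ with $\vartheta\in(0,1)$ rational. A free group then has torsion, which is impossible. $\square$

## 4 The polynomials $\phi_r$

Define
$$\phi_{1/0}=0,\qquad\phi_{0/1}=\lambda,\qquad\phi_{1/1}=-i\lambda,\qquad\phi_{r\oplus s}=\phi_r\phi_s-\phi_{r\ominus s}.$$
The *values* of a Farey interval $[r,s]$ are $x=\phi_r$, $y=\phi_s$, $z=\phi_{r\ominus s}$ and $w=\phi_{r\oplus s}$. By induction, $z$ and $w$ are the two roots $\xi$ of the symmetric equation $x^2+y^2+\xi^2=xy\xi$, so
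$$z+w=xy,\qquad zw=x^2+y^2.\tag{2}$$
Two further inductions, using (1) and (2), give
$$\Phi_r(\lambda^2)=2-\phi_r(\lambda)^2,\qquad\phi_r(i\bar\lambda)=\overline{\phi_{1-r}(\lambda)}.\tag{3}$$
The second identity lets us interchange left and right endpoints. This is what "by symmetry" means below.

**Lemma 5.** *If $\lambda\in U$ and $r\in[0,1]$ is rational, then $\phi_r(\lambda)\notin[-2,2]$ and $|\phi_r(\lambda)|>1$.*

**Proof.** Attach the pair of words $((1),(-1))$ to $[0,1]$. If $(u,v)$ is attached to an interval, attach $(u,uv)$ and $(vu,v)$ to its left and right parts. The identity $\operatorname{tr}AB+\operatorname{tr}AB^{-1}=\operatorname{tr}A\operatorname{tr}B$ in $SL(2,\mathbb C)$ shows inductively that $x=\phi_u$, $y=\phi_v$ and $w=\phi_{uv}=\phi_{vu}$. This proves the first assertion. Also by induction, $vu$ is obtained from $uv$ by interchanging its last two entries, which differ. The second assertion follows from parts 1 and 3 of Proposition 2. $\square$

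Fix $r\in(0,1)$ and put $x=\phi_r$. List the Farey intervals with left endpoint $r$ in order of decreasing length, and let $y_0,y_1,\dots$ be the values at their right endpoints. Define $y_{-1},y_{-2},\dots$ likewise from the intervals with right endpoint $r$. For $r=0$ we use only $n\ge-1$, with $y_{-1}=0$. We call the $y_n$ the *neighbours* of $x$. By (2),
$$y_{n+1}+y_{n-1}=xy_n,\qquad y_{n+1}y_{n-1}=y_n^2+x^2.\tag{4}$$

For the rest of this section $\lambda\in U$. Then $x=2\cosh\varepsilon$ with $\varepsilon=l+i\theta$ and $l>0$. Solving (4) gives
$$y_n=-ix\,\frac{\sinh\zeta_n}{\sinh\varepsilon},\qquad\zeta_n=\zeta_0+n\varepsilon=a_n+ib_n.\tag{5}$$
Put $F_n=\sinh^2a_n+\sin^2b_n$ and $E=\sinh^2l+\sin^2\theta$. Then
$$|y_n|^2=|x|^2F_n/E,\qquad|x|^2=4(\sinh^2l+\cos^2\theta).\tag{6}$$

The next lemma is a descent step. Ng and Tan [18] used a descent of this kind with the constant $1/2$ in place of $\sqrt2$.

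**Lemma 6.** *If $|x|<\sqrt2$ and $|a_n|\le l$, then*
$$\min(|y_{n-1}|,|y_n|,|y_{n+1}|)^2\le\tfrac14|x|^2(|x|^2+2)<|x|^2.$$

**Proof.** Put $\gamma=-2\cos2\theta$. By (6), $2\cosh2l=|x|^2+\gamma$, so $0<\gamma\le2$. Since $2F_n=\cosh2a_n-\cos2b_n$, we have $F_{n-1}+\gamma F_n+F_{n+1}=2E\cosh2a_n$. Hence
$$|y_{n-1}|^2+\gamma|y_n|^2+|y_{n+1}|^2\le|x|^2(|x|^2+\gamma).$$
Finally, $(|x|^2+\gamma)/(2+\gamma)\le(|x|^2+2)/4$. $\square$

Part 2 of the following lemma is a form of a connectedness result of Bowditch [2].

**Lemma 7.** *Let a Farey interval have values $x,y,z,w$, and let $m=\min(|x|,|y|)$.*

1. *Every rational $r$ in the interval satisfies $|\phi_r|\ge\min(m,\sqrt2)$.*
2. *If $m>2$ then $|w|\ge|xy|/2$.*

**Proof.** 1. Let $\mu\ge1$ be the infimum of $|\phi_r|$ over the interval, and suppose that $\mu<\min(m,\sqrt2)$. If $|\phi_r|$ is close to $\mu$, then $r$ is an interior point, so all neighbours of $\phi_r$ have modulus at least $\mu$. Apply Lemma 6 at an index with $|a_n|\le l$ and let $|\phi_r|\to\mu$. This gives $\mu^2\le\mu^2(\mu^2+2)/4$, a contradiction.

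2. By (2) it suffices to show that $|w|\ge|z|$. This is clear for $[0,1]$. Otherwise we may suppose that the parent interval has endpoint values $x,z$ and mediant value $y$. If $|z|\le2$ then $|y|>|z|$. If $|z|>2$ then $|y|\ge|xz|/2>|z|$ by induction. In both cases $|w|\ge|x||y|-|z|>|z|$. $\square$

## 5 The angle condition

Let $\lambda$ lie in the open first quadrant $Q$. We construct Farey intervals $I_0\supset I_1\supset\cdots$, with values $x_k,y_k,z_k,w_k$, starting from $I_0=[0,1]$.

- If $\operatorname{Im}w_k>0$, the mediant of $I_k$ replaces its left endpoint.
- If $\operatorname{Im}w_k<0$, the mediant replaces its right endpoint.
- If $w_k$ is real, the construction stops and we call $\lambda$ *terminal*.

Thus $\operatorname{Im}x_k>0>\operatorname{Im}y_k$ for every $k$. Using principal arguments, put $\kappa_k=\arg x_k-\arg y_k$, so that $\kappa_0=\pi/2$.

**Proposition 8.** *Let $\lambda\in U\cap Q$. Whenever $I_k$ is defined,*
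$$\arg x_k-\pi/2<\arg w_k<\arg y_k+\pi/2.\tag{7}$$
*In particular $\kappa_k<\pi/2$ for $k\ge1$. If $\lambda$ is not terminal, every endpoint is eventually replaced.*

**Proof.** For $k=0$, (7) follows from $w_0=-i\lambda^2$. Let $k\ge1$, assume (7) at all earlier steps, and write $x,y,z,w$ for the values of $I_k$. Then $\kappa_k<\pi/2$ and
$$\arg x-\pi/2\le\arg z\le\arg y+\pi/2.$$
The claim (7) is equivalent to $\operatorname{Re}(w\bar x)>0$ and $\operatorname{Re}(w\bar y)>0$. By symmetry it is enough to prove the first inequality.

If $|y|<|x|$, then $x^2+y^2$ has an argument in $(\arg x+\arg y,\,2\arg x)$. So $w=(x^2+y^2)/z$ has an argument in $(\arg x-\pi/2,\,\arg x+\pi/2)$, as required. We therefore assume
$$|y|\ge|x|,\qquad\operatorname{Re}(w\bar x)\le0,$$
and seek a contradiction.

In the rest of this proof $y_n$ denotes the $n$th neighbour of $x$. Then $y=y_j$ and $w=y_{j+1}$ for some $j\ge0$, and $y_0,\dots,y_j$ are right endpoint values of successive intervals of the construction. Since $x\in Q$, we may take $0<\theta<\pi/2$. Then $\sinh\varepsilon$ and $\tanh\varepsilon$ lie in $Q$. For $0\le n\le j$ we have $\arg(iy_n/x)\in[0,\pi/2)$, so $\sin b_n>0$ by (5). We may therefore normalise $\zeta_0$ so that
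$$0<b_0<\dots<b_j<\pi.\tag{8}$$
This bounds $j$ in terms of $\theta$, so the last assertion of the proposition will follow once (7) is proved.

*Step 1: the position of $\zeta_{j+1}$.* Put $h=\tanh l/\tan\theta$. By (5), $\operatorname{Re}(y_n\bar x)$ has the sign of
$$P_n=h\sin b_n-\tanh a_n\cos b_n.$$
Thus $P_j>0\ge P_{j+1}$. If $b>0$ and $b+\theta<\pi/2$, then
$$\tanh a<h\tan b\quad\Longrightarrow\quad\tanh(a+l)<h\tan(b+\theta),\tag{9}$$
because $\tanh(a+l)\le\max(\tanh a,0)+\tanh l$ and $\tan b+\tan\theta<\tan(b+\theta)$. So $b_{j+1}<\pi/2$ would give $P_{j+1}>0$, as would $b_{j+1}=\pi/2$. Hence
$$\pi/2<b_{j+1}<\pi+\theta,\qquad\tanh a_{j+1}\le h\tan b_{j+1}.\tag{10}$$

Let $J\ge j$ be the last index with $b_J<\pi$. We claim that $a_J<0$. If $J=j$, then (10) gives $a_{j+1}<l$, which is the claim. If $J>j$ and $a_J\ge0$, then $\tanh(-a_J)<h\tan(\pi-b_J)$. Repeated use of (9) gives $\tanh(-a_{j+1})<h\tan(\pi-b_{j+1})$, contrary to (10).

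In particular $a_{-1}<0$, so $y_{-1}\ne0$ and the left endpoint of $I_k$ is not $0$. Thus $y_{-1}$ is an earlier left endpoint value and lies in $Q$.

*Step 2: the case $|x|<\sqrt2$.* Lemma 7 gives $|y_n|\ge|x|$ for all $n\ge j$. Since $a_j<0$, some $n\ge j+1$ has $|a_n|\le l$. This contradicts Lemma 6.

*Step 3: preparation for $|x|\ge\sqrt2$.* For $n\ge j$, Lemma 7 gives $|y_n|\ge\sqrt2$, and also $|y_{n+1}|>|y_n|\ge|x|$ if $|x|>2$. In either case $F_n\ge E/2$.

Suppose that $a_{J+1}\ge0$. The non-negative numbers $-a_J$ and $a_{J+1}$ have sum $l$, while $\pi-b_J$ and $b_{J+1}-\pi$ have sum $\theta$. The function $\sinh^2$ on $(0,\infty)$ is strictly superadditive, as is $\sin^2$ on $(0,\pi/2)$. So $F_J+F_{J+1}\le E$, with equality only if $\zeta_{J+1}=i\pi$. This is incompatible with $F_J,F_{J+1}\ge E/2$.

Hence $a_{J+1}<0$, and so $a_j<-l$. If $b_j>\pi/2$, then $P_j>0$ gives $\tanh l<h\tan(\pi-b_j)$, that is, $b_j<\pi-\theta$. This inequality also holds if $b_j\le\pi/2$. We have shown that
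$$a_{J+1}<0,\qquad b_j<\pi-\theta,\qquad J\ge j+1.\tag{11}$$

*Step 4: the case $|x|>2$.* Here $\sinh l>\sin\theta$. By (10) and (11), $a_j+a_{j+1}<-l$ and $\pi-\theta<b_j+b_{j+1}<2\pi$. Therefore
$$F_{j+1}-F_j=\sinh(a_j+a_{j+1})\sinh l+\sin(b_j+b_{j+1})\sin\theta<-\sinh^2l+\sin^2\theta<0.$$
This contradicts $|y_{j+1}|>|y_j|$.

*Step 5: the case $\sqrt2\le|x|\le2$.* Put
$$t^2=\frac{4E}{|x|^2}=\frac{\sinh^2l+\sin^2\theta}{\sinh^2l+\cos^2\theta},$$
so that $|y_n|^2=4F_n/t^2$. Then $F_n\ge t^2/2$ for $n\ge j$. Part 2 of Lemma 7 shows that $|y_{-1}|$ and $|y_0|$ do not both exceed $2$. So
$$F_\nu\le t^2\quad\text{for some }\nu\in\{-1,0\}.\tag{12}$$
The quantity $t^2$ is monotone in $\sinh^2l\in[0,\sin^2\theta]$, whence
$$t^2\ge\min(\tan^2\theta,\,2\sin^2\theta)\ge4\sin^2(\theta/2).$$
Define $d>0$ by $\sinh^2d=t^2/2-\sin^2(\theta/2)$. Then
$$\sinh^2d\ge t^2/4\ge\sin^2(\theta/2).\tag{13}$$

Call $n\ge j$ a *return* if $b_n$ is within $\theta/2$ of $\pi\mathbb Z$. Every return has $|a_n|\ge d$. One of $J,J+1$ is a return $N$ with $|b_N-\pi|\le\theta/2$, and $a_N\le-d$ by (11). Each return is followed by another within $K=\lceil\pi/\theta\rceil\ge3$ steps. Since $a_n\to+\infty$, it follows that $Kl\ge2d$. With $M=N-\nu\ge1$ we obtain
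$$|a_\nu|\ge d+Ml\ge(1+2M/K)\,d.\tag{14}$$
If $2M\ge K$, then $F_\nu>4\sinh^2d\ge t^2$, contrary to (12). So $2M\le K-1<\pi/\theta$, and
$$b_\nu=b_N-M\theta>\pi/2-\theta/2>\pi/4.$$

Next, $\sinh\zeta_{-1}=\tfrac i2y_{-1}\tanh\varepsilon$ has negative real part, since $y_{-1}$ and $\tanh\varepsilon$ lie in $Q$. As $a_{-1}<0$, this gives $\cos b_{-1}>0$, and so $b_{-1}<\pi/2$ by (8). Together with (11), this yields
$$b_\nu<\min(\pi/2+\theta,\ \pi-\theta)\le3\pi/4.\tag{15}$$
Thus $\sin^2b_\nu>1/2$, and (12) implies
$$\sinh^2a_\nu<2\sinh^2d+2\sin^2(\theta/2)-\tfrac12.\tag{16}$$
We show that this is impossible.

- If $K=3$, the right side of (16) is at most $3\sinh^2d$, by (13) and $\sin^2(\theta/2)<1/2$. Also $\theta\ge\pi/3$, so $\sinh d\ge1/2$ and $d>0.48$. The increasing function $\sinh(5d/3)/\sinh d$ equals $1.78\ldots>\sqrt3$ at $d=0.48$. By (14) the left side exceeds $3\sinh^2d$.
- If $K=4$, then $\theta<\pi/3$, so the right side is less than $2\sinh^2d$. By (14) the left side is at least $\frac94\sinh^2d$.
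- If $K\ge5$, then (15) gives $M\theta>\pi/2-3\theta/2$. So $2M>K-4$, and hence $2M\ge K-3$. By (14) the left side is at least $(7/5)^2\sinh^2d=1.96\sinh^2d$. Since $\theta<\pi/4$, the right side is less than $2\sinh^2d-0.2$. This forces $\sinh^2d>5$, whereas $\sinh^2d<t^2/2<1/2$.

All cases lead to a contradiction, so (7) holds. $\square$

## 6 The periodic spectrum for $\sigma=1$

**Lemma 9.** *The terminal points are dense in $U\cap Q$.*

**Proof.** Suppose that an open disc $V\subseteq U\cap Q$ contains no terminal point. By connectedness, all its points generate the same infinite sequence $I_k$. Evaluate everything at the centre of $V$, and write $\dot f=f'/f$. Put $\delta_k=\dot x_k-\dot y_k$ and $B_k=[\dot x_k,\dot y_k,\dot w_k]$, where
$$[\xi,\eta,\omega]=\operatorname{Im}\big((\omega-\eta)\overline{(\xi-\eta)}\big).$$
The bracket is alternating, so $B_{k-1}=-[\dot x_k,\dot y_k,\dot z_k]$ for $k\ge1$. Differentiating $zw=x^2+y^2$ gives $\dot z+\dot w-2\dot y=2(\dot x-\dot y)x^2/(x^2+y^2)$. Hence
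$$B_k-B_{k-1}=2|\delta_k|^2\,\frac{|x_ky_k|^2\sin2\kappa_k}{|x_k^2+y_k^2|^2}\ge0.\tag{17}$$
Since $\delta_0=0$ and $\delta_1=\pm1/\lambda$, we have $B_k\ge B_1>B_0=0$ for $k\ge1$.

By Proposition 8, the functions $\kappa_k$, $\pi/2-\kappa_k$ and $\pi/2+\arg(w_k/y_k)$ are positive and harmonic on $V$ for $k\ge1$. Harnack's gradient estimate gives a constant $C$, depending only on $V$, such that
$$|\delta_k|\le C\min(\kappa_k,\pi/2-\kappa_k),\qquad B_1\le B_k\le C\pi|\delta_k|.$$
So $B_k$ is bounded, and $|\delta_k|$, $\kappa_k$ and $\pi/2-\kappa_k$ are all bounded below by some $\beta>0$. The increments (17) tend to zero, and therefore
$$\max(|x_k/y_k|,\,|y_k/x_k|)\to\infty.\tag{18}$$

Suppose that $x_k$ is the value replaced at step $k$. By (2) and Lemma 5,
$$\Big|\frac{w_k}{y_k}+\frac{y_k}{w_k}\Big|=\Big|x_k-\frac{x_k^2}{y_kw_k}\Big|\le|x_k|+|x_k|^2.$$
The same holds with $x$ and $y$ interchanged. By (18) at step $k+1$, the value replaced at step $k$ tends to infinity. Every endpoint is eventually replaced, so $|x_k|,|y_k|\to\infty$. Part 2 of Lemma 7 now gives, for large $k$,
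$$\Big|1-\frac{w_k}{x_ky_k}\Big|=\frac{|x_k^2+y_k^2|}{|x_ky_kw_k|}\le\frac2{|x_k|^2}+\frac2{|y_k|^2}\to0.$$

Thus $\arg w_k=\arg x_k+\arg y_k+o(1)$. Equivalently, $\kappa_{k+1}$ differs by $o(1)$ from the absolute value of the argument of the value replaced at step $k$. That absolute value is therefore at least $\beta/2$ for large $k$. Using again that every endpoint is replaced, both $|\arg x_k|$ and $|\arg y_k|$ are at least $\beta/2$ for large $k$. Their sum is $\kappa_k$, so $\kappa_{k+1}\le\kappa_k-\beta/2+o(1)$. This is impossible for a positive sequence. $\square$

**Lemma 10.** *Every terminal point of $U\cap Q$ lies in $\widetilde{\mathcal R}$.*

**Proof.** Suppose that the construction for $\lambda_0$ stops at $I_k$, whose mediant is $r=p/q$. By (7) and Lemma 5, $t_0=\phi_r(\lambda_0)>2$. Paths lift under non-constant polynomials, so there is a continuous curve $\lambda(t)$, $t\ge t_0$, starting at $\lambda_0$ with $\phi_r(\lambda(t))=t$. Keep $I_0,\dots,I_k$ fixed. We claim that the conditions
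$$\operatorname{Im}x_n>0>\operatorname{Im}y_n\quad(0\le n\le k),\qquad\kappa_n<\pi/2\quad(1\le n\le k)\tag{19}$$
hold along the whole curve.

If not, consider the first $t$ at which they fail. There the $x_n$ lie in the closed first quadrant and the $y_n$ in the closed fourth quadrant. Any two of $x_n,y_n,w_n$ have non-negative real inner product. No triple $x_n,y_n,w_n$ is entirely real, since running (2) backwards would make both $\lambda$ and $-i\lambda$ real, and $\phi_r(0)=0$.

Suppose that a left endpoint value $x$ is real. In this paragraph let $y_n$ denote its neighbours, and let $y_j$ be the last one that occurs as a right endpoint value together with $x$. Then $y_{-1},y_{j+1}$ lie in the closed first quadrant and $y_0,y_j$ in the closed fourth. By (4), $\operatorname{Im}(y_{n+1}\bar y_n)$ is independent of $n$. It is at most $0$ for $n=-1$ and at least $0$ for $n=j$, so it vanishes. Thus all the $y_n$ lie on one line $\omega\mathbb R$, and
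$$-x^2=y_{-1}^2+y_0^2-xy_{-1}y_0\in\omega^2\mathbb R.$$
If $x=0$, this forces $y_{-1}=y_0=0$, a real triple. So, by symmetry, no endpoint value vanishes, and $\omega$ is real or imaginary. If $\omega$ is real we again have a real triple. If $\omega$ is imaginary, then $y_j$ and $y_{j+1}$ are non-zero and point in opposite directions, which is also excluded. By symmetry, no endpoint value is real.

It remains to exclude $\kappa_n=\pi/2$ with $n\ge1$. Write $x,y,z,w$ for the values of $I_n$. Since $zw\ne0$ we have $|x|\ne|y|$, say $|x|>|y|$. Then $(z/x)(w/x)=1+y^2/x^2>0$. Both factors have arguments in $[-\pi/2,0]$, so both are positive. Their sum $y$ is then real, which we have excluded. This proves (19).

As $t\to\infty$ we have $\lambda(t)\to\infty$, so $w_n/(x_ny_n)\to1$ for each $n$. By (19), $\arg w_n=\arg x_n+\arg y_n+o(1)$. Induction on $n$ gives
$$0=\arg\phi_r=q\arg\lambda(t)-p\pi/2+o(1).$$
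Hence $\rho(t)=\lambda(t)^2$ has asymptotic direction $e^{i\pi p/q}$, and $\Phi_r(\rho(t))=2-t^2<-2$ by (3). Near infinity the real locus of $\Phi_r$ consists of $2q$ arcs with distinct asymptotic directions. So the curve $\rho(t)$ lies in the component described in part 2 of Proposition 3, and $\lambda_0^2\in\mathcal R$. $\square$

**Theorem 11.** *$U=\widetilde{\mathcal R}$, and this set is the exterior of a Jordan curve.*

**Proof.** By Lemma 4 and Propositions 2 and 3, $\partial\mathcal R$ is a Jordan curve enclosing $0$. Hence $\widetilde{\mathcal R}$ is the exterior of a Jordan curve, and so equals the interior of its closure. Lemmas 9 and 10 show that $U\cap Q$ lies in this closure. By invariance under $\lambda\mapsto i\lambda$, so does the open set $U$. Thus $U\subseteq\widetilde{\mathcal R}$, and Lemma 4 gives the reverse inclusion. $\square$

## 7 Proof of the main theorem

We now use the fact that $U$ is connected. For $c\in\Omega$ and a finite interval $\Lambda\subset\mathbb Z$, let $A_\Lambda$ be the compression of $A_c$ to $\Lambda$. Put $\Delta_\Lambda(\mu)=\det(\mu-A_\Lambda)$, with $\Delta_\emptyset=1$, and $G^\Lambda=(\mu-A_\Lambda)^{-1}$. By Proposition 2, no $\Delta_\Lambda$ vanishes on $U$.

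**Lemma 12.** *The diagonal entries $G^\Lambda_{jj}$ are bounded on compact subsets of $U$, uniformly in $c$, $\Lambda$ and $j$.*

**Proof.** If $\Lambda^-$ and $\Lambda^+$ are the parts of $\Lambda$ on either side of $j$, then $G^\Lambda_{jj}=\Delta_{\Lambda^-}\Delta_{\Lambda^+}/\Delta_\Lambda$. Also $|G^\Lambda_{jj}|\le1$ for $|\mu|\ge3$.

First let $j$ be an end of $\Lambda$, and write $m=G^\Lambda_{jj}$. Attaching one more site at that end, with either sign, produces the determinants $(\mu\mp m)\Delta_\Lambda$. So the holomorphic functions $m/\mu$ omit $\pm1$ on $U$, and form a normal family by Montel's theorem. They are bounded for $|\mu|\ge3$ and $U$ is connected, so they are locally uniformly bounded.

For general $j$ we have $1/G^\Lambda_{jj}=\mu\pm m^-\pm m^+$, where each $m^\pm$ is zero or of the type just treated. These functions are locally uniformly bounded, have no zeros, and have modulus at least $1$ for $|\mu|\ge3$. By Hurwitz's theorem no limit of them has a zero in $U$. So they are locally uniformly bounded away from zero. $\square$

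For a word $u$ of length $n$, let $L_u(\mu)\ge0$ be $1/n$ times the logarithm of the spectral radius of $T_u(\mu)$. This is a continuous function of $\mu$. Put $g=\frac12\log(1/\sigma)$. Floquet theory and the substitution $f_n=\sigma^{n/2}\tilde f_n$ show that the periodic operator generated by $\sigma u$ has spectrum
$$\{\sqrt\sigma\,\mu:\ L_u(\mu)=g\}.\tag{20}$$

**Lemma 13.** *Let $0<\sigma\le1$, and let $V\subseteq U$ be an open disc on which $L_u\ge g$ for every word $u$. Then $\sqrt\sigma\,V$ does not meet $S_\sigma$.*

**Proof.** For $u=(c_1,\dots,c_n)$ with $n\ge2$, the entries of $T_u$ are, up to sign, $\Delta_{[1,n]}$, $\Delta_{[2,n]}$, $\Delta_{[1,n-1]}$ and $\Delta_{[2,n-1]}$. By Lemma 12, $\|T_u\|\le C|\Delta_{[1,n]}|$, with $C$ locally bounded on $U$. So the harmonic functions $n^{-1}\log|\Delta_{[1,n]}|$ lie between $L_u-n^{-1}\log C$ and $\log(|\mu|+2)$.

Any sequence of these functions with $n\to\infty$ therefore has a subsequence converging to a harmonic function $H$ on $U$, and $H\ge g$ on $V$. Since $H\ge\log(|\mu|-2)$ for large $\mu$, it is not constant. By the minimum principle and the connectedness of $U$, $H>g$ on $V$. Consequently, for each $\mu\in V$ there are $\eta,C'>0$ such that
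$$|\Delta_\Lambda(\mu)|\ge C'e^{(g+\eta)|\Lambda|}\qquad\text{for all }c\text{ and }\Lambda.$$

For $j<k$ in $\Lambda=[a,b]$, Cramer's rule gives
$$|G^\Lambda_{jk}|=|G^\Lambda_{kj}|=\Big|\frac{\Delta_{[a,j-1]}\Delta_{[k+1,b]}}{\Delta_{[a,b]}}\Big|=\frac{|G^{[a,b]}_{jj}|\,|G^{[j+1,b]}_{kk}|}{|\Delta_{[j+1,k-1]}|}\le C''e^{-(g+\eta)(k-j)}.$$
The compression of $A_{\sigma c}-\sqrt\sigma\mu$ to $\Lambda$ equals $\sqrt\sigma\,W(A_\Lambda-\mu)W^{-1}$, where $W=\operatorname{diag}(\sigma^{j/2})$. The entries of its inverse are thus $O(e^{-\eta|j-k|})$, so the inverses are bounded uniformly in $\Lambda$. Hence $A_{\sigma c}-\sqrt\sigma\mu$ and its adjoint are bounded below on finitely supported sequences, and the operator is invertible. $\square$

**Lemma 14.** *Let $0<\sigma<1$. If $L_u<g<L_v$ on an open disc $V$ for some words $u,v$, then $\sqrt\sigma\,V$ meets $\pi_{\infty,\sigma}$.*

**Proof.** Repeating the words, we may assume that they have the same length $n$ and that $\det T_u=\det T_v=1$. Shrink $V$ so that $\tau_u$ and $\tau_v$ avoid $[-2,2]$ on it. The dominant eigenvalues $z_u,z_v$ and their rank one spectral projections $\Pi_u,\Pi_v$ are then holomorphic on $V$.

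The matrices $X_{\pm1}$ have no common eigenvector. Indeed, their difference is nilpotent, and its kernel is invariant under neither. Hence there are words $u',v'$, possibly empty, such that $\Pi_vT_{u'}\Pi_u$ and $\Pi_uT_{v'}\Pi_v$ are non-zero at the centre of $V$. Shrinking $V$ again, $\operatorname{tr}(T_{v'}\Pi_vT_{u'}\Pi_u)$ has no zeros on $V$. For positive integers $a,b$, the words $\omega_k=u^{ka}u'v^{kb}v'$ satisfy
$$\tau_{\omega_k}=z_u^{ka}z_v^{kb}\big(\operatorname{tr}(T_{v'}\Pi_vT_{u'}\Pi_u)+o(1)\big).$$
So, with $s=a/(a+b)$, we have pointwise on $V$
$$L_{\omega_k}-g\to sL_u+(1-s)L_v-g=(L_v-L_u)(\chi-s),\qquad\chi=\frac{L_v-g}{L_v-L_u}\in(0,1).$$
If $\chi$ is not constant, choose $s$ strictly between two of its values. Then $L_{\omega_k}-g$ changes sign on $V$ for large $k$, and (20) gives the result.

Suppose that $\chi$ is a constant $s$. Then $sz_u'/z_u+(1-s)z_v'/z_v=0$ on $V$. Squaring gives the identity of rational functions
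$$s^2\frac{(\tau_u')^2}{\tau_u^2-4}=(1-s)^2\frac{(\tau_v')^2}{\tau_v^2-4}.$$
Letting $\mu\to\infty$ shows that $s=1/2$. Near infinity the two dominant eigenvalues are both asymptotic to $\mu^n$, and the identity shows that they have the same logarithmic derivative. They are therefore equal, so $\tau_u=\tau_v$. This contradicts $L_u<L_v$. $\square$

**Theorem 15.** *For every $\sigma\in(0,1]$ one has $S_\sigma=\overline{\pi_{\infty,\sigma}}$. Moreover*
$$S=\{\lambda\in\mathbb C:\lambda^2\notin\mathcal R\},$$
*and this set is a closed Jordan domain. If $\sigma<1$, then*
$$\big(\overline{\mathbb D}\cup\sqrt\sigma\,S\big)\setminus H_\sigma\ \subseteq\ S_\sigma\ \subseteq\ \mathbb C\setminus H_\sigma.$$

**Proof.** The inclusion $\overline{\pi_{\infty,\sigma}}\subseteq S_\sigma$ holds because $S_\sigma$ is closed. If $\sigma=1$ then $g=0$, so Lemma 13 applies to every disc in $U$. Hence $S=\mathbb C\setminus U$, and Theorem 11 identifies this set.

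Let $\sigma<1$, and let $V$ be an open disc such that $\sqrt\sigma\,V$ misses $\pi_{\infty,\sigma}$. By (20), each $L_u-g$ has constant sign on $V$. By Lemma 14, this sign is the same for all $u$.

If the sign is negative, the words of length one show that $\sqrt\sigma\,V$ lies inside both ellipses. It then lies in $H_\sigma$, and misses $S_\sigma$ by Theorem 1. If the sign is positive, no $L_u$ vanishes on $V$. Then $V\subseteq U$, and $\sqrt\sigma\,V$ misses $S_\sigma$ by Lemma 13.

This proves that $S_\sigma=\overline{\pi_{\infty,\sigma}}$, and also that $\mathbb C\setminus S_\sigma\subseteq H_\sigma\cup\sqrt\sigma\,U$. The final inclusions follow from this, Theorem 1 and the main theorem of [5]. $\square$

## 8 Finite matrices and Julia sets

**Corollary 16.** *The eigenvalues of the finite matrices $A_\Lambda$, taken over all $c\in\Omega$ and all $\Lambda$, form a dense subset of $S$. The filled Julia set of each polynomial $\tau_u$ in part 3 of Proposition 2 lies in $\overline{\pi_\infty}$.*

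**Proof.** Hagger [11] proved that these eigenvalues have closure $\overline{\pi_\infty}$, which equals $S$ by Theorem 15. The Julia set of $\tau_u$ lies in $\overline{\pi_\infty}$ by [12]. It is the boundary of the compact filled Julia set, so the unbounded connected set $U$ cannot meet the latter. $\square$

The second statement was conjectured in [6]. For $\sigma<1$ we have not found an explicit description of the outer boundary of $S_\sigma$, and we have not excluded further holes outside $\overline{\mathbb D}\cup\sqrt\sigma\,S$.
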